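# Mean values of multiplicative functions of higher degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f:\mathbb N\to[-1,1]$ be arbitrary and let $d$ be fixed. We prove that $\prod_{a\mid n,\ \omega(a)\le d}f(a)$ has a mean value. For $d=1$ this is the conjecture of Erdős and Wintner settled by Wirsing. The statement fails if $d$ is allowed to tend to infinity, however slowly. We obtain an effective form, uniform in $f$ and relative to a general multiplicative weight. We also extend to every degree the Lipschitz estimate for mean values, Halász's dichotomy (for interactions of finite order), and Ruzsa's theorem on level sets of group-valued functions.

**Keywords.** Mean-value theorems, effective estimates, polynomial phases, local laws, sets of multiples.

**AMS Classification.** Primary 11N56; Secondary 11K65, 11N37, 11N60.

**Contents.** 1. Introduction and statement of results. 2. Applications. 3–6. Proofs of Theorems 1.1–1.4. 7. Proofs of the corollaries.

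## 1. Introduction and statement of results

Much of probabilistic number theory rests on the fact that, when tested against a multiplicative function, the prime factors of an integer behave almost independently. Wirsing [21] proved that every multiplicative $F:\mathbb N\to[-1,1]$ has the mean value predicted by independence. Halász [11] described the means of complex functions. Ruzsa [16] showed that the level sets of a multiplicative function with values in an abelian group have natural densities.

Write $M(x;f):=\sum_{n\le x}f(n)$. The ratios $M(x;rF)/M(x;r)$, where $r\ge0$ is multiplicative, were studied in [21], [15] and [8]. Tenenbaum [18], [19] made this comparison theory effective.

In all these results the primes contribute separately. When they interact, a mean value need not exist: Besicovitch [3] constructed a set of multiples without a density. Erdős, Hall and Tenenbaum [9, Theorem 3] showed that this cannot happen if the generators have boundedly many prime factors. Their theorem concerns monotone conditions and provides no cancellation. To our knowledge, even the following case has remained open: given a graph on the primes, do the integers whose prime factors span an even number of edges have a density?

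We develop a mean-value theory for interactions of any bounded order. Say that a function $P$ from $\mathbb N$ to an abelian group has *degree at most $d$* if
$$P(n)=\sum_{a\mid n}h(a),\qquad h(a)=0\quad(\omega(a)>d),\tag{1·1}$$
where $\omega(a)$ is the number of distinct prime factors of $a$. No other condition is imposed on $h$. Degree at most $1$ means additive up to a constant.

For $m\ge2$, let $\mathcal P_d(m)$ be the set of functions $\mathrm e^{2\pi iP/m}$ with $P$ integer-valued of degree at most $d$. Let $\mathcal W_d(m)$ be its convex hull, closed under pointwise limits. These classes are stable under products and conjugation. The class $\mathcal W_1(2)$ contains all multiplicative functions with values in $[-1,1]$.

Call a multiplicative function $r\ge0$ *admissible* if there are constants $A,B,\mathfrak b>0$ such that
$$r(p)\le A,\qquad\sum_{p,\ \nu\ge2}\frac{r(p^\nu)(\log p^\nu)^2}{p^\nu}\le B,\qquad\sum_{y<p\le z}\frac{r(p)}p\ge\mathfrak b\log\Big(\frac{\log z}{\log y}\Big)-B\quad(2\le y\le z).\tag{1·2}$$
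The last condition is weaker than Wirsing's hypothesis $\sum_{p\le x}r(p)(\log p)/p\sim\varrho\log x$, $\varrho>0$. Throughout, $r$ is admissible.

Our first result says that means vary slowly.

**Theorem 1.1.** *Let $d\ge1$, $m\ge2$. There is $c=c(d,m,A,B,\mathfrak b)>0$ such that, uniformly for $F\in\mathcal W_d(m)$, $x\ge2$ and $1\le w\le\sqrt x$,*
$$M(x;rF)-wM(x/w;rF)\ll M(x;r)\Big(\frac{\log2w}{\log x}\Big)^c.\tag{1·3}$$

For $d\ge2$ there is no Euler product, and a sum over friable integers takes its place. With $P^+(n)$ the largest prime factor of $n$, put
$$\Pi(x):=\sum_{P^+(n)\le x}\frac{r(n)}n,\qquad\mathfrak E(x;F):=\frac1{\Pi(x)}\sum_{P^+(n)\le x}\frac{r(n)F(n)}n,\qquad\mathfrak m(x;F):=\frac{M(x;rF)}{M(x;r)}.$$
We call $\lim\mathfrak m(x;F)$ the *$r$-mean* of $F$, and define the *$r$-density* of a set accordingly. The following is our main result.

**Theorem 1.2.** *Let $d\ge1$, $m\ge2$. Every $F\in\mathcal W_d(m)$ has an $r$-mean, equal to $\lim_{x\to\infty}\mathfrak E(x;F)$. More precisely, there are $q$ and $C$, depending only on $d,m,A,B,\mathfrak b$, such that*
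$$\sum_{j\ge0}\ \sup_{2^{2^j}\le x\le2^{2^{j+1}}}|\mathfrak m(x;F)-\mathfrak E(x;F)|^q\le C\tag{1·4}$$
*and, for every increasing sequence $(x_j)$,*
$$\sum_j|\mathfrak E(x_{j+1};F)-\mathfrak E(x_j;F)|^q\le C.\tag{1·5}$$

*Remarks.* (i) Thus $M(x;rF)=M(x;r)\{\mathfrak E(x;F)+O(\varepsilon)\}$ outside $O(\varepsilon^{-q})$ intervals $[y,y^2]$. Exceptional intervals occur already in degree $1$: take $F(p)=-1$ for $\sqrt y<p\le y$ and $F(p)=1$ otherwise.

(ii) For multiplicative functions, estimates of type (1·3) are due to Hildebrand [14], Elliott [7], and Granville and Soundararajan [10]. Our exponents are far weaker than those known in degree $1$.

We may also insert an arbitrary complex multiplicative factor.

**Theorem 1.3.** *Let $d\ge1$, $F\in\mathcal W_d(m)$, and let $g$ be multiplicative with $|g|\le1$. If*
$$\sum_p\frac{r(p)}p\Big\{1-\Re\big((g(p)p^{-i\tau})^{m^d}\big)\Big\}\tag{1·6}$$
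*diverges for every real $\tau$, then $\mathfrak m(x;gF)\to0$. If it converges for some $\tau$, then*
$$\mathfrak m(x;gF)=Kx^{i\tau}\mathrm e^{i\Theta(x)}+o(1),$$
*where $K$ is a constant, $\Theta$ is real, and $\Theta(x^u)-\Theta(x)\to0$ uniformly for $\frac12\le u\le2$.*

Some restriction on the interactions is necessary. The function $P(n)=\mathbf 1_{2\mid n}\log n$ has degree $2$, and the unweighted mean of $\mathrm e^{iP}$ is $\frac12+x^i/(2+2i)+o(1)$. For level sets, however, no torsion hypothesis is needed.

**Theorem 1.4.** *Let $P$ be a function of bounded degree with values in any abelian group. Then every level set of $P$ has an $r$-density.*

As in Hildebrand's proof [14] of Wirsing's theorem, we first establish slow variation. We derive it from an inequality of Bourgain [5] in complexity theory. The friable means are then treated by lowering the degree. Here we use the observation of Bogdanov and Viola [4] that a biased polynomial is determined by its derivatives, in an induction resembling that of Walsh [20]. We also use a binomial identity from the theory of local decoding [2], [1, §3.4].

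**Notation.** The letter $c$ denotes a positive constant which may change from line to line. Constants may depend on $d,m,A,B,\mathfrak b$. We write $n_y$ for the largest divisor of $n$ with $P^+(n_y)\le y$.

Let $\xi_p$ be independent random variables with $\mathbb P(\xi_p=\nu)$ proportional to $r(p^\nu)/p^\nu$. Put $N_x:=\prod_{p\le x}p^{\xi_p}$ and $N_{y,x}:=N_x/N_y$. Then
$$\mathfrak E(x;F)=\mathbb EF(N_x),\qquad\mathbb E\log N_x\ll\log x,\qquad\Pi(x)\asymp\exp\sum_{p\le x}r(p)/p.$$

A *phase of degree $d$* is a function $\mathrm e^{2\pi iP/m}$, where $P$ is a polynomial in finitely many variables, with integer coefficients and total degree at most $d$. A *mixture of degree $d$* is an average of such phases.

## 2. Applications

We begin with the statement announced in the abstract. The case $f\in\{0,1\}$, $r=1$ is the result on sets of multiples quoted above.

**Corollary 2.1.** (i) *For every $f:\mathbb N\to[-1,1]$ and every $d\ge1$, the function $\prod_{a\mid n,\ \omega(a)\le d}f(a)$ has an $r$-mean and satisfies (1·3)–(1·5).*

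(ii) *If $\psi(a)\to\infty$, there is $f:\mathbb N\to\{0,1\}$ for which $\prod_{a\mid n,\ \omega(a)\le\psi(a)}f(a)$ has no mean value.*

Ruzsa's theorem covers linear relations between additive functions. We can treat all algebraic relations.

**Corollary 2.2.** *Let $g_1,\dots,g_k$ be additive functions with values in a commutative ring, and let $R$ be a polynomial over that ring. Then $\{n:R(g_1(n),\dots,g_k(n))=0\}$ has an $r$-density.*

Next comes a non-archimedean limit law for divisor sums, requiring no information on the distribution of the summand.

**Corollary 2.3.** *Let $\ell$ be prime and let $h:\mathbb N\to\mathbb Z_\ell$ satisfy $|h(a)|_\ell\to0$ as $\omega(a)\to\infty$. Then $\sum_{a\mid n}h(a)$ has a limit law in $\mathbb Z_\ell$ for the weight $r$.*

For example, the number of distinct irreducible factors of $X^n-1$ over $\mathbb F_2$ has a limit law in $\mathbb Z_2$. It is the sum of $\varphi(a)/\mathrm{ord}_a(2)$ over odd $a\mid n$, and each term with $a>1$ is divisible by $2^{\omega(a)-1}$.

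Finally, any correlation with a function of lower degree forces structure.

**Corollary 2.4.** *Let $d\ge2$ and $F\in\mathcal P_d(m)$. Either $F\overline{F_1}$ has $r$-mean zero for every $F_1\in\mathcal P_{d-1}(m)$, or $F$ is a limit, in $r$-mean square, of finite linear combinations of elements of $\mathcal W_{d-1}(m)$.*

## 3. Proof of Theorem 1.1

### 3·1. Bourgain's inequality

Let $F\in\mathcal P_d(m)$, and suppose that the integers $n_0$ and $n_{i,0}n_{i,1}$ $(1\le i\le k)$ are pairwise coprime. Then
$$z\mapsto F(n_0n_{1,z_1}\cdots n_{k,z_k})\ \text{ is a phase of degree }d\text{ on }\{0,1\}^k,\tag{3·1}$$
because each term of (1·1) depends on at most $d$ of the $z_i$. The next lemma is a form of the estimate in [5].

**Lemma 3.1.** *Put $\varrho_d:=(2^{1-m}/m)^d$. Let $z$ be uniform on $\{0,1\}^k$, let $\Phi$ be a mixture of degree $d\ge0$, and let $|g_i|\le1$. Then*
$$\Big|\mathbb E\,\Phi(z)\prod_ig_i(z_i)\Big|\le\prod_i(1-\varrho_dt_i),\qquad t_i:=1-\big|\mathbb E\,g_i(z_i)^{m^d}\big|.$$

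*Proof.* We may assume that $\Phi$ is a phase. The case $d=0$ is clear. For $d\ge1$, expand the $m$-th power of the expectation using $m$ independent copies of $z$. Condition on the set $E$ of coordinates where all copies agree, and on all values outside $E$.

The common values on $E$ are uniform. In these variables the terms of degree $d$ occur $m$ times and disappear, while $g_i$ becomes $g_i^m$. By induction, the $m$-th power has modulus at most
$$\mathbb E\prod_{i\in E}(1-\varrho_{d-1}t_i)=\prod_i(1-m\varrho_dt_i)\le\prod_i(1-\varrho_dt_i)^m.\qquad\square$$

**Lemma 3.2.** *Let $k\ge2$ be even and let $\Phi$ be a Borel function supported on $[0,1]^k$. Suppose that $z\mapsto\Phi(t_{1,z_1},\dots,t_{k,z_k})$ is a mixture of degree $d$ for all choices of $t_{i,0},t_{i,1}\in[0,1]$. Put*
$$D(s):=\int_{t_1+\dots+t_k=s}\Phi(t)\,\mathrm dt_1\cdots\mathrm dt_{k-1}.$$
*Then $D(s)-D(s')\ll k\mathrm e^{-\varrho_dk}+k^2\sqrt{|s-s'|}$ for $|s-s'|\le1$.*

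*Proof.* Let $0<u\le1$. If $z$ has $j$ coordinates equal to $1$, then
$$D\big(s+(j-\tfrac k2)u\big)=\int_{\sum t_i=s}\Phi\big((t_i+u(z_i-\tfrac12))_i\big).$$
Multiply by $\mathrm e^{\pi ij/m^d}$ and average over $z$. For $t\in[u/2,1-u/2]^k$, Lemma 3.1 bounds the averaged integrand by $\mathrm e^{-\varrho_dk}$. For each $z$, the other $t$ contribute at most $2ku$, since some argument of $\Phi$ is then within $u$ of $0$ or $1$.

The value $j=k/2$ has the largest probability, which is at least $1/(k+1)$. Isolating it gives
$$D(s)=\sum_{0<|j|\le k/2}a_jD(s+ju)+O\big(k\mathrm e^{-\varrho_dk}+k^2u\big),$$
with $|a_j|\le1$ independent of $s$ and $u$. Now average over $0<u\le U$. Since $|D|\le1$, the sum becomes a function of $s$ with Lipschitz constant at most $2k/U$. Take $U=\sqrt{|s-s'|}$. $\square$

### 3·2. Arithmetic lemmas

**Lemma 3.3.** *Let $\Psi\ge0$ satisfy $\Psi(np^\nu)\le2\Psi(n)$ whenever $p\nmid n$. For $v\ge1$,*
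$$\mathbb E\big[\Psi(N_x)\mathbf 1_{v-1<\log N_x\le v}\big]\ll\mathbb E\Psi(N_x)/v.$$

*Proof.* We follow Halberstam and Richert [12]. Let $z=\mathrm e^v$ and restrict $n$ to $P^+(n)\le x$. Since $v\le z/n+\sum_{p^\nu\|n}\log p^\nu$,
$$v\sum_{n\le z}r(n)\Psi(n)\le z\sum_n\frac{r(n)\Psi(n)}n+\sum_{\substack{np^\nu\le z\\ p\nmid n,\ p\le x}}r(n)r(p^\nu)\Psi(np^\nu)\log p^\nu.\tag{3·2}$$
As $\sum_{p^\nu\le w}r(p^\nu)\log p^\nu\ll w$, the right side is $\ll z\Pi(x)\mathbb E\Psi(N_x)$. $\square$

Fix an integer $Q\ge2$ with $\mathfrak b\log Q\ge B+1$. The *block of height $H$* is the set of primes with $H<\log p\le QH$.

**Lemma 3.4.** *There are constants $l\in\mathbb N$, $\kappa\in(0,1)$ and $H_0$ with the following property. Let $H\ge H_0$ and $1/H\le\eta\le1$. Let $X=\prod p^{\xi_p}$ over the block of height $H$, and let $V$ be a sum of $l$ independent uniform variables on $[0,1]$, independent of $X$. Then $\log X+\eta V$ has density at least $\kappa/H$ on a subinterval of $[0,2lQH]$ of length $\kappa H$.*

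*Proof.* The sum of $r(p)/p$ over the block is $\asymp1$. Draw $p$ from the block with probability proportional to $r(p)/p$, and let $U$ be uniform on $[0,1]$. By the Brun–Titchmarsh inequality, $(\log p+\eta U)/H$ has a density $\sigma\ll1$ supported on $[1,Q+1]$. Hence $\int|\widehat\sigma|^2\ll1$. Also $|\widehat\sigma(\tau)|\le1-c$ for $|\tau|\ge1$, since $\tau t$ lies in a given arc of length $\delta$ with $\sigma$-probability $O(\delta)$.

By Fourier inversion, $\sigma^{*l}$ differs from a $1$-Lipschitz function by $O((1-c)^l)$. It takes a value at least $1/(lQ)$. So, for a large fixed $l\ge3$, it exceeds $1/(2lQ)$ on an interval of length $\gg1$.

Tuples with a repeated prime contribute $O(\mathrm e^{-H})$ to this density, as one sees by integrating first over a third variable. Finally, for distinct primes of the block, $\mathbb P(X=p_1\cdots p_l)\gg\prod r(p_i)/p_i$. $\square$

The next estimate is known [18, §7·1]. We include a proof to make its uniformity clear.

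**Lemma 3.5.** *For $x\ge2$ we have $M(x;r)\asymp x\Pi(x)/\log x$.*

*Proof.* The upper bound follows from (3·2). Let $L=\log x$ be large. For the lower bound it suffices to show that $\mathbb P(L-2\le\log N_x\le L)\gg1/L$. Apply Lemma 3.4 with $H=L/(4lQ)$ and $\eta=1/l$. It remains to show that $\log(N_x/X)$ falls with probability $\gg1$ in a prescribed interval $\mathcal I\subset[L/2,L]$ of length $\kappa H/2$.

Take $y=x^\delta$, with $\delta$ a constant so small that $Q\log y\le\kappa H/4$ and $\mathbb P(\log N_y\le\kappa H/4)\ge\frac12$. A random walk with steps $\log p$, drawn as above from $(y,y^Q]$, visits the first half of $\mathcal I$ within $1/\delta$ steps. Discarding repetitions as before, we see that $\log N_{y,y^Q}$ lies in that half with probability $\gg1$. With probability $\gg1$, no prime exceeding $y^Q$ divides $N_x/X$. These three events are independent. $\square$

### 3·3. Completion of the argument

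By convexity we may take $F\in\mathcal P_d(m)$. Write $L=\log x$, $N=N_x$ and $\phi(v)=\mathrm e^v\mathbf 1_{v\le0}$. For $s\le L$,
$$\gamma_F(s):=\mathbb E\big[F(N)\phi(\log N-s)\big]=\frac{M(\mathrm e^s;rF)}{\mathrm e^s\Pi(x)}.$$
By Lemma 3.5, it suffices to prove
$$\gamma_F(s)-\gamma_F(L)\ll\varepsilon^c/L\qquad\big(1/L\le\varepsilon\le\tfrac12,\ (1-\varepsilon)L\le s\le L\big),\tag{3·3}$$
and we may assume that $\varepsilon$ is small.

Put $\eta=\sqrt\varepsilon$, $H=\eta L$ and $I=\lfloor\log(1/\eta)/\log Q\rfloor$. Apply Lemma 3.4 to the blocks of heights $Q^iH$ $(0\le i<I)$, obtaining independent variables $t_i=\log X_i+\eta V_i$. On enlarging the probability space, we get events $E_i$ of probability $\kappa^2$, given which $t_i$ is uniform on an interval of length $\kappa Q^iH$. The triples $(X_i,t_i,\mathbf 1_{E_i})$ are independent. Divide each of these intervals into cells of length $h:=\kappa H$.

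Let $k=2\lfloor\kappa^2I/4\rfloor\asymp\log(1/\varepsilon)$, and let $E$ be the event that at least $k$ of the $E_i$ occur. Then
$$\mathbb P(E^c\mid N)\le2^k\Psi(N),\qquad\Psi(N):=\prod_i\big(1-\tfrac12\mathbb P(E_i\mid X_i)\big).$$
Lemma 3.3 applies to $\Psi$. So the contribution of $E^c$ to $\gamma_F(s)$ is
$$\ll2^k(1-\kappa^2/2)^I/L\ll\varepsilon^c/L.$$

On $E$, select the first $k$ indices for which $E_i$ occurs, and put $\Lambda=\log N+\eta\sum V_i$, summed over these indices. Condition on all the $\mathbf 1_{E_i}$, on the cells containing the selected $t_i$, and on the $\xi_p$ outside the selected blocks. The selected pairs $(X_i,t_i)$ remain independent, each $t_i$ being uniform on its cell. Thus $\Lambda$ has conditional density at most $1/h$, supported on an interval $\mathcal J$ of length $kh$.

The conditional expectation of $F(N)$ given the selected $t_i$ satisfies the hypothesis of Lemma 3.2 after rescaling. Indeed, given two values of each $t_i$, draw two corresponding values of $X_i$ and use (3·1). Hence the conditional density $D$ of $\Lambda$, weighted by $F(N)$, satisfies
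$$D(v)-D(v')\ll\varepsilon^c/h\qquad(|v-v'|\le\varepsilon L).$$

For $v\ge L/4$, Lemma 3.3 gives
$$\mathbb P(E,\ v\in\mathcal J)\le\mathbb P\big(|\log N-v|\le kh+kl\eta\big)\ll kh/L.$$
Remove the conditioning. On $E$ and in the range $v\ge L/4$, the density of $\Lambda$ is $\ll k/L$, and its weighted density varies by $\ll k\varepsilon^c/L$ over distances at most $\varepsilon L$. Therefore
$$\mathbb E\big[\mathbf 1_EF(N)\{\phi(\Lambda-s)-\phi(\Lambda-L)\}\big]\ll k\varepsilon^c/L+\mathrm e^{-L/4}.$$

Finally, with $\zeta=kl\eta$,
$$|\phi(\log N-s)-\phi(\Lambda-s)|\le\zeta\phi(\Lambda-s)+\mathbf 1_{0<\Lambda-s\le\zeta}.$$
The expectation of the right side on $E$ is $\ll k\zeta/L$. This proves (3·3). $\square$

## 4. Proof of Theorem 1.2

### 4·1. Deleting a block

A *Poisson vector* is a finite vector of independent Poisson variables, whose means may vanish. All bounds in §§4·1–4·2 are independent of the dimension and of these means.

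Let $U$ be a function of independent variables $X_1,\dots,X_J$, with $|U|\le1$. Let $I$ be an independent random set of indices, containing each index with probability at most $\theta$. Then
$$\mathbb E\,\big|\mathbb E(U\mid X_i,\ i\in I)-\mathbb EU\big|^2\le\theta.\tag{4·1}$$
Indeed, in the orthogonal Hoeffding decomposition $U=\sum_SU_S$, the left side is $\sum_{S\ne\varnothing}\mathbb P(S\subset I)\|U_S\|_2^2$.

**Lemma 4.1.** *Let $d\ge1$, $k=2m\,d!$, $n=m\,k!-1$ and $R=\binom nk$. If $G$ is a mixture of degree $d$ which is an average of translates of a single phase, then*
$$G(v)^{R-1}\qquad\text{and}\qquad\prod_{\substack{Z\subset\{1,\dots,n\}\\|Z|=k}}G\Big(\sum_{i\in Z}v_i\Big)\tag{4·2}$$
*are mixtures of degree $d-1$, in $v$ and in $(v_1,\dots,v_n)$ respectively.*

*Proof.* For $0\le t\le d$,
$$\binom{n-t}{k-t}\equiv\binom{-1-t}{k-t}=(-1)^t\binom kt\pmod m.$$
This is $1$ for $t=0$ and $0$ otherwise. All translates of a polynomial have the same part of degree $d$. In the first product, that part occurs $R-1\equiv0$ times. In the second, a monomial of degree $d$ involving exactly $t\ge1$ of the vectors $v_i$ occurs $\binom{n-t}{k-t}\equiv0$ times. $\square$

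**Lemma 4.2.** *Let $X_1,\dots,X_J$ be independent Poisson vectors with sum $S$, and let $\Phi$ be a mixture of degree $d$. Then*
$$\frac1J\sum_j|\mathbb E\Phi(S-X_j)-\mathbb E\Phi(S)|\ll J^{-c}.\tag{4·3}$$
*If $X_j=X_j'+X_j''$, all these Poisson vectors being independent, then also*
$$\frac1J\sum_j\mathbb E\big|\mathbb E[\Phi(S-X_j'')\mid X_j']-\mathbb E\Phi(S)\big|\ll J^{-c}.\tag{4·4}$$

*Proof.* We prove (4·3) by induction on $d$, the case $d=0$ being trivial. We may assume that $\Phi$ is a phase and $J\ge2$. Put $b=\mathbb E\Phi(S)$ and $b_j=\mathbb E\Phi(S-X_j)$.

Choose uniformly a set $I$ of $K=\lfloor\sqrt J\rfloor$ indices, and then $j\in I$. Write $S_I=\sum_{i\in I}X_i$ and $G_I(v)=\mathbb E\Phi(v+S-S_I)$. Apply (4·1) to $\Phi(S)$ and, for each fixed $j$, to $\Phi(S-X_j)$. Averaging also over $I$ and $j$, we get
$$\mathbb E|G_I(S_I)-b|\le J^{-1/4},\qquad\mathbb E|G_I(S_I-X_j)-b_j|\le J^{-1/4}.\tag{4·5}$$
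The induction hypothesis applies to $G_I^{R-1}$ and the $K$ vectors indexed by $I$. With (4·5), it gives
$$\mathbb E|b^{R-1}-b_j^{R-1}|\ll J^{-c}.$$

For $i\in I$, let $Y_i$ consist of $n$ independent Poisson vectors of mean $\mathbb EX_i/k$, the $Y_i$ being independent. Form the second product in (4·2) with $G=G_I$. At the point $\sum_{i\in I}Y_i$, each factor has the law of $G_I(S_I)$. After $Y_j$ is deleted, each has the law of $G_I(S_I-X_j)$. The induction hypothesis and (4·5) now give
$$\mathbb E|b^R-b_j^R|\ll J^{-c}.$$

We have $b^{R-1}(b-b_j)=b^R-b_j^R-b_j(b^{R-1}-b_j^{R-1})$, and symmetrically. Since $\max(|b|,|b_j|)\ge\frac12|b-b_j|$, it follows that
$$|b-b_j|^R\le2^{R-1}\big(|b^R-b_j^R|+|b^{R-1}-b_j^{R-1}|\big).$$
Hölder's inequality yields (4·3).

For (4·4), condition on all the $X_i'$ and apply (4·3) to the $X_i''$. This replaces $\Phi(S-X_j'')$ by $\Phi(S)$ with an acceptable error. Then use (4·1) with $I$ a random singleton. $\square$

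### 4·2. Variation of the friable means

**Proposition 4.3.** *Let $X_1,\dots,X_J$ be independent Poisson vectors with partial sums $S_j$, and let $\Phi$ be a mixture of degree $d$. Put*
$$\delta_j:=\mathbb E\big|\mathbb E[\Phi(S_j)\mid X_j]-\mathbb E\Phi(S_{j-1})\big|.$$
*Then $\sum_j\delta_j\ll J^{1-c}$.*

*Proof.* We argue by induction on $d$, and may assume that $\Phi$ is a phase and $d\ge1$. Let $0<\varepsilon<1$, and let $t$ be the last index with $\delta_t>2\varepsilon$. If there is none, the sum is at most $2\varepsilon J$. Otherwise there is $w$, either zero or a value of $X_t$, such that
$$b:=\mathbb E\Phi(w+S_{t-1})\quad\text{satisfies}\quad|b|>\varepsilon.$$

Put $K=\lceil\sqrt J\rceil$ and redefine $X_j=0$ for $t\le j\le K^2$. This does not affect $\delta_j$ for $j<t$. Split the indices into $K$ consecutive windows of length $K$. For a window $W$, put
$$G_W(v)=\mathbb E\Phi\Big(v+w+\sum_{i\notin W}X_i\Big),\qquad H_W(v)=\mathbb E\Phi\Big(v+\sum_{i<\min W}X_i\Big).$$
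For $j\in W$, let $V_j=\sum_{i\in W,\,i\le j}X_i$ and
$$e_j=\mathbb E|G_W(V_j)-b|+\mathbb E|G_W(V_j-X_j)-b|.$$
Apply (4·4) to the $K$ window sums, cutting every window at the same position, and sum over the positions. This gives $\sum_je_j\ll K^{2-c}$.

The function $\Phi_W:=H_W\overline{G_W}$ is a mixture of degree $d-1$, since the terms of degree $d$ cancel. Moreover
$$|b|\delta_j\le\mathbb E\big|\mathbb E[\Phi_W(V_j)\mid X_j]-\mathbb E\Phi_W(V_j-X_j)\big|+e_j.$$
The induction hypothesis, applied in each window, gives $\sum_{j<t}\delta_j\ll K^{2-c}/\varepsilon$. The original terms with $j\ge t$ contribute at most $2+2\varepsilon J$. Take $\varepsilon$ to be a small negative power of $2J$. $\square$

For $F\in\mathcal W_d(m)$ and $y\le x$, set
$$\Delta(y,x):=\mathbb E\big|\mathbb E[F(N_x)\mid N_{y,x}]-\mathfrak E(y;F)\big|.$$
Clearly $|\mathfrak E(x;F)-\mathfrak E(y;F)|\le\Delta(y,x)$.

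**Proposition 4.4.** *For any $J$ disjoint intervals $(y_j,x_j]$ we have $\sum_j\Delta(y_j,x_j)\ll J^{1-c}$.*

*Proof.* By convexity, take $F\in\mathcal P_d(m)$. Put $Y=\mathrm e^J$. Since $\Delta(y,x)\le2\mathbb P(N_{y,x}>1)$, the intervals below $Y$ contribute $\ll\log2J$. At most one interval straddles $Y$.

For the others, couple the $\xi_p$ $(p>Y)$ with independent Poisson variables $v_p$ of mean $r(p)/p$. By (1·2), we may arrange that $\xi_p=v_p\le1$ for all these $p$ with probability $1-O(1/J)$.

Given $N_Y=a$, the function $F(a\prod p^{v_p})$ agrees with a phase of degree $d$ on vectors of zeros and ones. Replacing it by this phase, and $\xi_p$ by $v_p$, changes each $\Delta$ by $O(1/J)$. Now condition on $N_Y$, use the triangle inequality, and apply Proposition 4.3 to the intervals together with the gaps preceding them. $\square$

In particular, among disjoint intervals, at most $O(\varepsilon^{-1/c})$ have $\Delta>\varepsilon$. Summing over dyadic $\varepsilon$ proves (1·5) for large $q$.

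### 4·3. Completion of the argument

We claim that, for $y=x^{1/u}\ge2$ and $u\ge1$,
$$\mathfrak m(x;F)-\mathfrak E(x;F)\ll\{1/u+\Delta(y,x)\}^c.\tag{4·6}$$
Put $\varepsilon=\{1/u+\Delta(y,x)\}^{1/3}$. We may assume that $\varepsilon\le\frac12$, and then $\varepsilon\ge1/L$, where $L=\log x$. For $(1-\varepsilon)L\le s\le L$, formula (3·3) and Lemma 3.5 give
$$\gamma_F(s)-\mathfrak m(x;F)\gamma_1(s)\ll\varepsilon^c/L,\qquad\gamma_1(s)\gg1/L.$$

Integrate against the symmetric tent function $w$ of height $1$ on this interval. With $\psi(v)=\int w(s)\phi(v-s)\,\mathrm ds$, we obtain
$$\mathbb E\big[\{F(N_x)-\mathfrak m(x;F)\}\psi(\log N_x)\big]\ll\varepsilon^{1+c},\qquad\mathbb E\psi(\log N_x)\gg\varepsilon.$$
Here $0\le\psi\le1$, and $\psi$ has Lipschitz constant at most $2/(\varepsilon L)$. Replacing its argument by $\log N_{y,x}$ shows that
$$\big|\mathbb E\big[\{F(N_x)-\mathfrak E(y;F)\}\psi(\log N_x)\big]\big|\le\Delta(y,x)+\frac{4\,\mathbb E\log N_y}{\varepsilon L}\ll\varepsilon^2.$$
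Hence $\mathfrak m(x;F)-\mathfrak E(y;F)\ll\varepsilon^c$, and (4·6) follows.

Now let $0<\delta<\frac12$. By (4·6), there is $u=2^t\ll\delta^{-O(1)}$ such that, for $x\ge2^u$, the inequality $|\mathfrak m(x;F)-\mathfrak E(x;F)|>\delta$ forces $\Delta(x^{1/u},x)>1/u$.

For each $j\ge t$ whose supremum in (1·4) exceeds $\delta$, choose such an $x$. As $j$ runs through a residue class modulo $t+1$, the intervals $(x^{1/u},x]$ are disjoint. By Proposition 4.4, only $\ll\delta^{-O(1)}$ of the suprema exceed $\delta$. This proves (1·4).

Finally, (1·5) shows that $\mathfrak E(x;F)$ converges, and (1·4) that $\mathfrak m(x;F)$ has the same limit. $\square$

We record a consequence. The indicator of $\{n:n_y=a\}$ belongs to $\mathcal W_1(m)$, so this set has $r$-density $\mathbb P(N_y=a)$. For fixed $y$, finitely many such sets therefore cover all integers outside a set of arbitrarily small $r$-density.

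## 5. Proof of Theorem 1.3

### 5·1. Reduction to independent factors

Put $\mathbb D_x(g,g')^2:=\sum_{p\le x}r(p)\{1-\Re\,g(p)\overline{g'(p)}\}/p$. We use Tenenbaum's form of Halász's inequality [18, Corollary 2.1]. For admissible $r$, multiplicative $g$ with $|g|\le1$, $x\ge3$ and $T\ge1$, it states that
$$\mathfrak m(x;g)\ll(1+D)\mathrm e^{-D}+\frac1{\sqrt T}+\frac1{\log x},\qquad D:=\min_{|\tau|\le T}\mathbb D_x(g,n^{i\tau})^2.\tag{5·1}$$

Colour the primes independently and uniformly with $k$ colours, obtaining classes $\mathcal Q_1,\dots,\mathcal Q_k$. For any fixed bounded sequence $(a_p)$, the series
$$\sum_p\{\mathbf 1_{\mathcal Q_i}(p)-1/k\}\,a_p\,p^{-s}\tag{5·2}$$
converge almost surely at $s=\frac34$, and hence for all $s$ with $\Re s=1$. Taking $a_p=r(p)$, we see that the restriction $r_i$ of $r$ to integers composed of primes in $\mathcal Q_i$ is almost surely admissible.

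Fix such a colouring and factor $n=b_1\cdots b_k$ accordingly. Given $0<\eta<1$, a *box* is a set of integers defined by
$$x_i/(1+\eta)<b_i\le x_i\qquad(1\le i\le k),$$
where the $x_i$ are powers of $1+\eta$. Under the weight $r$, the $b_i$ are independent on each box. By Theorem 1.1, the weight of the $i$-th side is asymptotic to $\eta M(x_i;r_i)/(1+\eta)$ as $x_i\to\infty$.

**Lemma 5.1.** *For fixed $Y$ and $x\to\infty$, the boxes contained in $[1,x]$ with $\min x_i>Y$ have total weight at least $\{1-k\eta+o(1)\}M(x;r)$.*

*Proof.* Any other integer $n\le x$ satisfies $n>x/(1+\eta)^k$, or has some $b_i\le Y$. Theorem 1.1 deals with the first case. For the second, the indicator of each set $\{b_i=a\}$ belongs to $\mathcal W_1(2)$, and has $r$-mean zero by Theorem 1.2. $\square$

### 5·2. The divergent case

Choose the colouring so that (5·2) converges on $\Re s=1$ for $a_p=r(p)g(p)^{m^d}$ as well. Then (1·6), restricted to any $\mathcal Q_i$, diverges for all $\tau$. By Dini's theorem the divergence is uniform on compact sets. By (5·1), the mean of $g^{m^d}$ on each side of a box has modulus at most $\frac14$ once $\min x_i$ is large.

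On such a box, draw two independent copies $b_{i,0},b_{i,1}$ of each $b_i$. By the Cauchy–Schwarz inequality,
$$\tfrac12\,\mathbb E\big|g(b_{i,0})^{m^d}+g(b_{i,1})^{m^d}\big|\le\sqrt{17/32}<\tfrac34.$$
By (3·1), convexity and Lemma 3.1, the mean of $gF$ on the box has modulus at most $(1-\varrho_d/4)^k$. Thus
$$\limsup_{x\to\infty}|\mathfrak m(x;gF)|\le(1-\varrho_d/4)^k+k\eta.$$
Let $\eta\to0$ and then $k\to\infty$.

### 5·3. The convergent case

We adapt the classical argument of Rényi and Delange [17, ch. III.4]. Write
$$g(n)=n^{i\tau}\zeta(n)|g(n)|\mathrm e^{i\theta(n)},$$
with $\zeta$ multiplicative, $\zeta^{m^d}=1$, $\theta$ additive and $|\theta(p^\nu)|\le\pi/m^d$. The expression in braces in (1·6) is at least $1-\cos\theta(p)$. Hence $\sum r(p)\theta(p)^2/p<\infty$.

By Cauchy–Schwarz, $\Theta(x):=\sum_{p\le x}r(p)\theta(p)/p$ has the stated slow variation, and
$$\sum_{p^\nu\le x}\frac{r(p^\nu)|\theta(p^\nu)|\log p^\nu}{p^\nu}=o(\log x).\tag{5·3}$$

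Put $\Psi(n)=|\mathrm e^{i\theta(n/n_y)}-\mathrm e^{i\Theta(x)-i\Theta(y)}|$. By Chebyshev's inequality, $\mathbb E\Psi(N_x)\to0$ as $y\to\infty$, uniformly for $x\ge y$. Since $\Psi(np^\nu)\le\Psi(n)+|\theta(p^\nu)|$ for $p\nmid n$, formula (3·2) gives
$$M(x;r\Psi)\log x\ll x\Pi(x)\mathbb E\Psi(N_x)+\sum_{np^\nu\le x}r(n)r(p^\nu)|\theta(p^\nu)|\log p^\nu.$$
For fixed $\varepsilon>0$, the terms with $n\le x^\varepsilon$ contribute $\ll x\Pi(x^\varepsilon)\ll\varepsilon^{\mathfrak b}x\Pi(x)$. The others contribute $o(x\Pi(x))$, by Lemma 3.5 and (5·3). Therefore $\limsup_x\mathfrak m(x;\Psi)\to0$ as $y\to\infty$.

Now $F':=\zeta|g|F$ belongs to $\mathcal W_d(2m^d)$. For fixed $y$, splitting according to $n_y$ shows that $\mathrm e^{i\theta(n_y)}F'(n)$ has an $r$-mean. By Cauchy's criterion, $\mathrm e^{-i\Theta(x)}\mathfrak m(x;\mathrm e^{i\theta}F')$ tends to a limit $K'$.

Finally, $M(x/w;r)/M(x;r)$ tends to $1/w$ for fixed $w$, and is $\ll w^{-1/2}$ uniformly by Lemma 3.5. Partial summation restores the factor $n^{i\tau}$ and gives the theorem with $K=K'/(1+i\tau)$. $\square$

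## 6. Proof of Theorem 1.4

### 6·1. Concentration and torsion

The following is a finite version of Ruzsa's concentration principle [16], obtained by his method of averaging over characters.

**Lemma 6.1.** *For each $\delta>0$ there are $\ell\ge1$, $C$ and $x_0$ with the following property. Let $x\ge x_0$, and draw $b,b'\le x$ independently with weight $r$. If $g$ is additive with values in an abelian group and $\mathbb P(g(b)=g(b'))\ge\delta$, then*
$$\sum_{p\le x,\ \ell g(p)\ne0}r(p)/p\le C.$$

*Proof.* Constants may depend on $\delta$. We may assume that the group is countable. By orthogonality, the closed symmetric set
$$E=\{\chi:|\mathfrak m(x;\chi\circ g)|^2\ge\delta/2\}$$
has Haar measure at least $\delta/2$ in the compact dual. It contains the trivial character.

Translates of $E$ by elements of word lengths $0,3,6,\dots$ with respect to $E$ are disjoint. So every element of the group $H$ generated by $E$ is a product of $O(1)$ elements of $E$. This group is closed and has index at most $2/\delta$. Its annihilator $H^\perp$ is therefore killed by $\ell=\lfloor2/\delta\rfloor!$.

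By (5·1) and the triangle inequality for $\mathbb D_x$, each $\chi\in H$ has some $\tau_\chi\ll1$ with $\mathbb D_x(\chi\circ g,n^{i\tau_\chi})\ll1$.

Suppose that $1/\log x\le|\tau|\ll1$. The primes in $(\mathrm e^{1/|\tau|},x]$ for which $(\tau\log p)/2\pi$ is within $\eta$ of an integer have reciprocal sum $2\eta\log(|\tau|\log x)+O(1)$, by the prime number theorem. For small fixed $\eta$, (1·2) then gives
$$\mathbb D_x(1,n^{i\tau})^2\ge c\log(|\tau|\log x)-O(1).$$
Consequently $\tau_{\chi^2}-2\tau_\chi\ll1/\log x$ for all $\chi\in H$. Taking suprema, we obtain $\tau_\chi\ll1/\log x$, and so $\mathbb D_x(\chi\circ g,1)^2\ll1$. Averaging over $H$ bounds the sum of $r(p)/p$ over $p\le x$ with $g(p)\notin H^\perp$. $\square$

Let $\mathcal N:=\{p:\xi_p\ge1\}$. Call a set $\mathcal S$ of squarefree integers exceeding $1$ *thin* if the probability that some element of $\mathcal S$ has all its prime factors in $\mathcal N\cap(y,\infty)$ tends to $0$ as $y\to\infty$.

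**Proposition 6.2.** *Let $P$ be given by (1·1), with $d\ge1$. If $\{P=0\}$ has positive upper $r$-density, then*
$$\mathcal S_\ell:=\{a\text{ squarefree}:\ \omega(a)=d,\ \ell h(a)\ne0\}$$
*is thin for some $\ell\ge1$.*

*Proof.* Suppose not. By the zero–one law, for each $\ell$, the set $\mathcal N$ almost surely contains the prime factors of infinitely many pairwise coprime elements of $\mathcal S_\ell$. In a random colouring with $d$ colours, one of these almost surely receives every colour. By Fubini's theorem we may fix a colouring with admissible $r_i$ such that, for every $\ell$,
$$\text{almost surely, }\ \ell h(p_1\cdots p_d)\ne0\ \text{ for some }p_i\in\mathcal N\cap\mathcal Q_i\ (1\le i\le d).\tag{6·1}$$

Apply Lemma 5.1 with small fixed $\eta$, select a box rich in zeros of $P$, and enlarge its sides to $[1,x_i]$. We find $\delta>0$ such that, for every $Y$, there are $x_i>Y$ with
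$$\mathbb P\big(P(b_1\cdots b_d)=0\big)\ge\delta,$$
where the $b_i\le x_i$ are drawn independently with weights $r_i$.

Take two independent copies $b_{i,0},b_{i,1}$ of each $b_i$, independent of $\mathcal N$. By $d$ applications of Cauchy–Schwarz, $P$ vanishes at all $2^d$ resulting products with probability at least $\delta^{2^d}$.

Let $T(b_1,\dots,b_d)$ be the sum of $h(q_1\cdots q_d)$ over prime powers $q_i\mid b_i$, $q_i>1$. It is additive in each variable. Every other term of $P(b_1\cdots b_d)$ omits a colour. Write $\partial_i$ in the $i$-th place for the difference of the values at $b_{i,1}$ and $b_{i,0}$. Taking the alternating sum, we get $T(\partial_1,\dots,\partial_d)=0$ with probability at least $\delta^{2^d}$.

We claim that, for $0\le j\le d$, there are $\ell_j\ge1$ and $\delta_j>0$, independent of large $Y$, such that with probability at least $\delta_j$,
$$\ell_jT(p_1,\dots,p_j,\partial_{j+1},\dots,\partial_d)=0\quad\text{for all }p_i\in\mathcal N\cap\mathcal Q_i\cap[1,Y]\ (i\le j).\tag{6·2}$$
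We have just proved the case $j=0$. Given the claim for $j<d$, condition on the sets $\mathcal N\cap\mathcal Q_i$ $(i\le j)$ and on the pairs $b_{i,0},b_{i,1}$ $(i>j+1)$. With probability at least $\delta_j/2$, the conditional probability of (6·2) is at least $\delta_j/2$.

In that case, regard the whole family of expressions in (6·2) as one additive function $g$ of the $(j+1)$-th variable, with values in a power of the group. By Lemma 6.1 for $r_{j+1}$, we have $\ell g(p)=0$ for all $p\le Y$ in $\mathcal Q_{j+1}$, outside a set with $\sum r(p)/p\ll1$. The independent set $\mathcal N\cap\mathcal Q_{j+1}$ avoids the exceptions with probability $\gg1$. This proves the claim for $j+1$.

Take $j=d$ and let $Y\to\infty$. Since $T(p_1,\dots,p_d)=h(p_1\cdots p_d)$, we contradict (6·1). $\square$

### 6·2. Completion of the argument

Let $\mathcal A$ be the set of bounded functions which can be approximated, in the seminorm $\limsup_x\mathfrak m(x;|\cdot|)$, by finite linear combinations of elements of $\bigcup_{d,m}\mathcal W_d(m)$. This is an algebra, and all its elements have $r$-means by Theorem 1.2.

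After subtracting a constant from $P$, it suffices to prove the following assertion by induction on $d$:

*If $P$ has bounded degree, and $\ell_0P$ has degree at most $d$ for some $\ell_0\ge1$, then $\mathbf 1_{P=0}\in\mathcal A$.*

For $d=0$, either $P$ never vanishes or $\ell_0P=0$. In the second case, averaging over the characters of the group generated by the values of $P$ shows that $\mathbf 1_{P=0}$ belongs to some $\mathcal W_{d'}(2\ell_0)$.

Let $d\ge1$, and write $P(n)=\sum_{a\mid n}h(a)$. We may assume that $\{P=0\}$ has positive upper $r$-density. Proposition 6.2, applied to $\ell_0P$, gives a multiple $\ell$ of $\ell_0$ for which $\mathcal S_\ell$ is thin.

Call $n$ *$y$-regular* if $n/n_y$ is squarefree and has no divisor in $\mathcal S_\ell$. The indicator of these integers belongs to $\mathcal W_d(2)$: attach an independent uniform sign to each forbidden divisor and average. By Theorem 1.2 and thinness, their $r$-density tends to $1$ as $y\to\infty$.

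If $n$ is $y$-regular and $n_y=a$, then
$$P(n)=P_a(n):=\sum_{\substack{e\mid n,\ e_y=1\\ e\text{ squarefree},\ e\notin\mathcal S_\ell}}\ \sum_{a'\mid a}h(a'e).$$
The function $P_a$ has bounded degree, and $\ell P_a$ has degree at most $d-1$. Hence $\mathbf 1_{n_y=a}\mathbf 1_{P_a(n)=0}$ belongs to $\mathcal A$. Finite sums of these functions approximate $\mathbf 1_{P=0}$ arbitrarily well. $\square$

## 7. Proofs of the corollaries

### 7·1. Proof of Corollary 2.1

Replace the $f(a)$ by independent signs with means $f(a)$. The product becomes a random element of $\mathcal P_d(2)$, so its expectation lies in $\mathcal W_d(2)$. This proves (i).

For (ii) we adapt Besicovitch's construction. By a theorem of Erdős [13, ch. 2], the density of the integers with a divisor in $(x^{1-\varepsilon},x]$ tends to $0$ as $x\to\infty$ and then $\varepsilon\to0$. For $j\ge1$, choose $\varepsilon_j$ so that this density is at most $2^{-j-2}$ for large $x$. Then choose $k_j$ with $k_j\varepsilon_j$ large, and finally $x_j$ so large that $\psi(a)\ge k_j$ for $a>x_j^{1-\varepsilon_j}$.

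Let $f$ vanish on the sets
$$\mathcal B_j=\{a\in(x_j^{1-\varepsilon_j},x_j]:\omega(a)\le k_j\},$$
and equal $1$ elsewhere. With $y=x_j^{1/k_j}$, the mean of $\log n_y$ over $n\le x_j$ is $\ll\log y$. So $n/n_y\in\mathcal B_j$ for at least half of these $n$.

The set of multiples of $\bigcup\mathcal B_j$ thus has upper density at least $\frac12$. By the Davenport–Erdős theorem [6], its lower density is the limit of the densities for finite subfamilies, and is therefore at most $\frac14$. $\square$

### 7·2. Proofs of Corollaries 2.2 and 2.3

Since $\mathbf 1_{a\mid n}\mathbf 1_{a'\mid n}=\mathbf 1_{[a,a']\mid n}$, the degree of a product of ring-valued functions is at most the sum of their degrees. Corollary 2.2 follows from Theorem 1.4.

In Corollary 2.3, the divisor sum has bounded degree modulo each power of $\ell$. So each residue class has an $r$-density, and these compatible densities define the limit law. $\square$

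### 7·3. Proof of Corollary 2.4

Suppose that the first alternative fails. After multiplying by $\overline{F_1}$, we may assume that $F$ has non-zero $r$-mean. Put $G_y(n):=\mathbb EF(N_y\,n/n_y)$, which belongs to $\mathcal W_d(m)$.

By Theorem 1.2, the $r$-mean of $|G_y-\mathfrak E(y;F)|^2$ is at most $2\sup_{x\ge y}\Delta(y,x)$. This tends to $0$ as $y\to\infty$, by Proposition 4.4. Hence $F\,\overline{G_y}/\overline{\mathfrak E(y;F)}$ tends to $F$ in $r$-mean square.

On the set $n_y=a$, the function $F\overline{G_y}$ is an average of functions $F(an/n_y)\overline{F(a'n/n_y)}$ with $P^+(a')\le y$. These belong to $\mathcal P_{d-1}(m)$, because the terms of (1·1) involving $d$ primes above $y$ cancel. Restricting to finitely many $a$ completes the proof. $\square$
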